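# The Möbius function and the primes against bounded-degree polynomials in the binary digits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Möbius function on $[1,2^n)$ has correlation at most $2^{-n^{1/2-o(1)}}$ with every polynomial over $\mathbb F_2$ of bounded degree in the binary digits. This settles Kalai's low-degree polynomial conjecture over $\mathbb F_2$ in every fixed degree; the quadratic case was open. We also prove the corresponding prime number theorem. Given a zero-free half-plane for Dirichlet $L$-functions, the Möbius bound becomes a power saving.

## 1. Introduction

Let $N=2^n$, and identify an integer $0\le x<N$ with its digit vector $(x_0,\dots,x_{n-1})\in\mathbb F_2^n$. Write $e(t)=e^{2\pi it}$, and let $w_S(x)=(-1)^{\sum_{i\in S}x_i}$ denote a Walsh character. The symbol $\log$ means $\log_2$.

Kalai's low-degree polynomial conjecture, recorded in [KKV, §1.2], predicts that
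$$\sum_{x<N}\mu(x)(-1)^{Q(x)}=o(N)$$
for every polynomial $Q$ over $\mathbb F_2$ of low degree.

### Previous results

- Green [G] treated Walsh characters $w_S$ with $|S|$ small, and deduced that $\mu$ is orthogonal to bounded-depth circuits.
- Bourgain [B], building on Mauduit and Rivat [MR1], settled degree one with the bound $N2^{-n^{1/10}}$.
- In higher degree, particular families were known. These include the Rudin–Shapiro polynomial $\sum x_ix_{i+1}$ (Tao, see [KKV]; Mauduit and Rivat [MR2]), block-counting functions (Hanna [H]), and automatic sequences (Müllner [Mü]).
- Kalai, Kumar and Volk [KKV] recently treated polynomials computable with at most $\varepsilon n$ multiplication gates. More generally, they treated bounded functions whose Walsh coefficients have $\ell^1$-norm at most $2^{\varepsilon n}$, for a small constant $\varepsilon$.

These results do not cover a general quadratic, whose Walsh $\ell^1$-norm is about $2^{n/2}$.

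### New results

A function $P:\mathbb F_2^n\to\mathbb R/\mathbb Z$ is a *polynomial of degree at most $d$* if all its $(d+1)$-fold differences vanish. We then call $e(P)$ a *phase of degree at most $d$*. This includes $(-1)^Q$ for ordinary polynomials $Q$ over $\mathbb F_2$, as well as non-classical phases.

Throughout, $f$ denotes either $\mu$ or $\Lambda-2\cdot1_{\rm odd}$, with $f(0)=0$, and $X\le N$ is arbitrary.

**Theorem 1.** For every $d\ge1$ there is $C_d$ such that every polynomial $P$ of degree at most $d$ satisfies
$$\Big|\sum_{x<X}f(x)e(P(x))\Big|\ll_d N\,2^{-\sqrt n/(\log n)^{C_d}}.$$

**Theorem 2.** Suppose that, for some $\sigma_0<1$, no Dirichlet $L$-function vanishes in $\Re s>\sigma_0$. Then there is $c=c(d,\sigma_0)>0$ such that every polynomial $P$ of degree at most $d$ satisfies
$$\Big|\sum_{x<X}\mu(x)e(P(x))\Big|\ll_{d,\sigma_0}N^{1-c}.$$

The hypothesis of Theorem 2, with $\sigma_0=7/8$, is a main result of the recent preprint [O]. Nothing else in this paper depends on it. Both theorems follow from an unconditional reduction to degree one.

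**Theorem 3.** For every $d$ there is $C$ such that the following holds for large $n$. Let $\lambda_0$ be an integer with $\log n\le\lambda_0\le n/4$, and put $\ell=\log(n/\lambda_0)$. Suppose that $\deg P\le d$ and $|\sum_{x<X}f(x)e(P(x))|\ge2^{-\lambda_0}N$. Then there is a set $S$ with
$$|S|\le\lambda_0\ell^C,\qquad\Big|\sum_{x<X}f(x)w_S(x)\Big|\ge2^{-\lambda_0\ell^C}N.$$

**Corollary 4.**

(a) Fix $d$ and $\varepsilon>0$. Let $Z\subseteq[0,N)$ be defined by at most $n^{1/2-\varepsilon}$ equations of degree at most $d$ over $\mathbb F_2$ in the digits. If $Z$ contains an odd number, then $\sum_{x\in Z}\Lambda(x)=(2+o(1))\,\#\{x\in Z:x\text{ odd}\}$.

(b) For every $k$, the Gowers norm $\|\mu\|_{U^k(\mathbb F_2^n)}$, taken with respect to bitwise addition, tends to $0$.

The full conjecture in [KKV] allows degree $(\log n)^{O(1)}$ and other prime fields. We do not prove those cases, and so we do not obtain the conjecture for $\mathsf{AC}^0[2]$ circuits.

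### Method

We follow the scheme that Milićević and Ranđelović [MiR] used over $\mathbb F_p[t]$, $p>d$. Vaughan's identity forces a leading part of the polynomial to be biased. Averaging over translates then replaces that part by lower-order terms, at a cost polynomial in the bias.

Over the integers, carries prevent $P(ab)$ from having bounded degree in the digits of $a$ and $b$, so we need a different source of bias. Section 4 obtains large Gowers norms for *integer* addition from the Type I and Type II sums. Section 3 converts these into bias for *bitwise* addition. The averaging step, Lemma 5, drives the inductions in Sections 3 and 5.

## 2. Conventions and degree lowering

Fix $d,\lambda_0,\ell$ as in Theorem 3, so that $2\le\ell\le\lambda_0$. Put $K=64d$. Let $s=2^r$ be the least power of two that is at least the number of subsets of $[K]$ of size at most $d$. Constants may depend on $d$, and in Section 3 also on a parameter $\rho$.

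### Large and small

Given $\lambda\ge\lambda_0$, call a number *large* if it is at least $2^{-\lambda\ell^{O(1)}}$. Call a set *small* if it has at most $\lambda\ell^{O(1)}$ elements. All statements are uniform in $\lambda\ge\lambda_0$. Hence a hypothesis "at least $2^{-\lambda}$" can be replaced by "large", and boundedly many such statements can be chained.

For $m\ge\lambda_0$, an $n$-element set has at most $2^{2m\ell}$ subsets of size at most $m$. So pigeonholing over small sets preserves largeness. Also, if a $[0,1]$-valued random variable has large mean, then it is large with large probability.

### Box averages

On a finite abelian group write $\partial_hF(x)=F(x+h)\overline{F(x)}$. For subgroups $H_1,\dots,H_k$, with $k\ge1$, put
$$[F]_{H_1,\dots,H_k}=\mathbb E_x\mathbb E_{h_i\in H_i}\partial_{h_1}\cdots\partial_{h_k}F(x).$$
This is nonnegative and symmetric in the $H_i$. By Cauchy–Schwarz,
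$$[F]_H\ge|\mathbb EF|^2,\qquad[F]_{H_1,\dots,H_{k+1}}\ge[F]_{H_1,\dots,H_k}^2.\tag{1}$$

We also use the box Cauchy–Schwarz inequality. Let $u_1,\dots,u_R$ be independent, and let each $g_j$ be $1$-bounded and not depend on $u_j$. Then
$$\Big|\mathbb E\,\Phi(u)\prod_jg_j(u)\Big|^{2^R}\le\mathbb E_{u^0,u^1}\prod_{\omega\in\{0,1\}^R}\mathcal C^{|\omega|}\Phi(u_1^{\omega_1},\dots,u_R^{\omega_R}).\tag{2}$$
Here $u^0,u^1$ are independent copies of $u$, and $\mathcal C$ is complex conjugation.

Let $V$ be the $\mathbb F_2$-span of a set $I$ of digit positions. For $S\subseteq I$ put
$$\mathcal E_{V,S}(F)=[Fw_S]_V=\mathbb E_x\mathbb E_{\xi\in V}w_S(\xi)\partial_\xi F(x)=\sum_{S':\,S'\cap I=S}|\mathbb E\,Fw_{S'}|^2.\tag{3}$$

### Components

Partition the digit positions into blocks, and let $V_b$ be the span of block $b$. For a set $B$ of blocks, let $x_B$ be $x$ with all digits outside $B$ set to zero. Define
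$$P_B(x)=\sum_{B'\subseteq B}(-1)^{|B\setminus B'|}P(x_{B'}).$$
Then $P=\sum_BP_B$ and $\deg P_B\le\deg P$. The component $P_B$ vanishes if $|B|>\deg P$, or if $P$ does not depend on some block of $B$. For $B\neq\emptyset$ we have $P_B(0)=0$.

The next lemma is a form of the translate-averaging argument of [MiR, §6]; compare also [BV].

**Lemma 5.** Let $\deg P\le k$, let $B\ne\emptyset$, and suppose that $P_B\ne0$. Assume one of the following.

(a) $P_{B'}=0$ for all $B'\supsetneq B$, and $[e(P)]_{(V_b)_{b\in B}}\ge\eta$.

(b) $\deg P_B\ge2$, and $|\mathbb E\,e(P_B)w|\ge\eta$ for a Walsh character $w$ on the blocks in $B$.

Then for every function $\phi$ there is a polynomial $P'$ of degree at most $k$ such that $\deg P'_B<\deg P_B$, $P'_{B'}=P_{B'}$ for all $B'\not\subseteq B$, and
$$|\mathbb E\,\phi\,e(P')|\ge\eta\,|\mathbb E\,\phi\,e(P)|.$$

*Proof.* We first find $Q=P_B+R$, of degree at most $k$ and depending only on $x_B$, with $|\mathbb Ee(Q)|\ge\eta$ and $\deg R_B<\deg P_B$.

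In case (b), take $e(R)=w$. In case (a), the derivatives annihilate every component except $P_B$. So the box average equals
$$\mathbb E_{x,y}\,e\Big(\sum_{B'\subseteq B}(-1)^{|B\setminus B'|}P_B(x_{B'}\oplus y_{B\setminus B'})\Big),$$
where $\oplus$ is bitwise addition. Fixing a suitable $y$ gives $Q$, with $R_B=0$.

Now use the identity
$$e(P(x))\,\overline{\mathbb Ee(Q)}=\mathbb E_t\,e\big(P(x)-Q(x\oplus t)\big).$$
For some $t$, the polynomial $P'=P-Q(\cdot\oplus t)$ has the required correlation. Only components indexed by subsets of $B$ have changed. Finally, $P'_B$ is the $B$-component of $P_B-P_B(\cdot\oplus t)-R_B(\cdot\oplus t)$, which has degree less than $\deg P_B$. ∎

## 3. From integer addition to bitwise addition

### Test functions

Call a function $D$ on a box $\Omega\subset\mathbb Z^I$ *flat* if the following holds. Whenever finite sets $U_1,\dots,U_s\subset\mathbb Z^I$ satisfy $U_1+\dots+U_s\subseteq\Omega$, the function $D(u_1+\dots+u_s)$ on $\prod U_j$ is a convex combination of products $g_1\cdots g_s$, where $g_j$ is $1$-bounded and does not depend on $u_j$.

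Flat functions are $1$-bounded. They are closed under products, conjugation, negation and convex combinations. They are also closed under composition with integer affine maps, which includes fixing coordinates.

The main example is a dual function, as in [GT]. For a $1$-bounded function $F$ on a finite abelian group $G$, put
$$D(y)=\mathbb E_{h\in G^s}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}\mathcal C^{|\omega|}F(y+\omega\cdot h).\tag{4}$$
Its pullback under any affine map $\mathbb Z^I\to G$ is flat. Indeed, put $y=\sum u_j$ and replace $h_j$ by $h_j-u_j$. The factor indexed by $\omega$ then does not depend on $u_j$ when $\omega_j=1$.

Let $M\le n$ and $\Omega_L=\{0,\dots,2^L-1\}^M$. Call its $M$ coordinates *cells*. Taking binary digits identifies $\Omega_L$ with $\mathbb F_2^{LM}$. For $0\le t<L$, *level $t$* consists of the $t$-th digit of every cell, and $V_t$ is its span. We abbreviate $\mathcal E_S=\mathcal E_{V_{L-1},S}$ for $S\subseteq[M]$. The *top part* of a Walsh character is its support in level $L-1$. Derivatives on $\Omega_L$ are bitwise.

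For $0<\rho\le1$, let $\mathcal D_\rho$ be the class of functions $D=\mathbb E_ID_I$ on $\Omega_L$, where

- $I\subseteq[M]$ contains each cell independently with probability $\rho$;
- $D_I$ is flat in the cells of $I$, for every fixing of the other cells.

This class is convex, and closed under conjugation and negation. It is preserved by integer affine substitutions made separately in each cell. Intersecting independent random sets shows that $\mathcal D_\rho\mathcal D_{\rho'}\subseteq\mathcal D_{\rho\rho'}$, and that $\mathcal D_\rho\subseteq\mathcal D_{\rho'}$ for $\rho'\le\rho$.

Let $\mathsf N_\theta$ be the noise operator that independently keeps each digit of level $L-1$ with probability $\theta$, and otherwise resamples it uniformly. It multiplies a character with top part $S$ by $\theta^{|S|}$. Deleting the resampled cells from $I$ shows that $\mathsf N_\theta\mathcal D_\rho\subseteq\mathcal D_{\theta\rho}$.

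**Lemma 6.** Let $D\in\mathcal D_\rho$ on $\Omega_{r+1}$, and let $w$ be a Walsh character with top part $S$. Then $|\mathbb E\,wD|\le2^{-c|S|}$, where $c=c(s,\rho)>0$.

*Proof.* A uniform element of $[0,2s)$ can be sampled as follows. With probability $1/(2s)$, take a sum of $s$ independent uniform bits; otherwise use a suitable residual distribution. Let $I'\subseteq I$ consist of the cells of $I$ that use the first option.

Condition on $I$, $I'$ and the cells outside $I'$. The remaining vector is $z_1+\dots+z_s$, with the $z_j$ independent and uniform in $\{0,1\}^{I'}$. By flatness we may apply (2) with $\Phi=w$. The right side of (2) factors over the cells.

By Lucas's theorem, digit $t$ of a sum of $s$ bits is their elementary symmetric polynomial of degree $2^t$ modulo $2$. For $t<r$, each monomial omits a variable and so cancels in (2). Digit $r$ is the product of all $s$ bits. Thus each cell of $S\cap I'$ contributes $1-2^{1-s}$, and each other cell contributes $1$.

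With $\kappa=(1-2^{1-s})^{2^{-s}}<1$, we conclude that
$$|\mathbb E\,wD|\le\mathbb E\,\kappa^{|S\cap I'|}=\big(1-\rho(1-\kappa)/(2s)\big)^{|S|}.\qquad∎$$

Put $L_1=r+1$ and $L_k=r+1+kL_{k-1}$.

**Proposition 7.** Let $1\le k\le d$. Let $F$ be a phase of degree at most $k$ on $\Omega_{L_k}$, let $D\in\mathcal D_\rho$, and suppose that $|\mathbb E\,FD|\ge2^{-\lambda}$. Then:

- $(A_k)$ there is a small $S$ with $\mathcal E_S(D)>0$;
- $(B_k)$ there is a small $S$ with $\mathcal E_S(F)$ large.

*Proof.* Each assertion is proved for all $\rho$. Lemma 6 gives $(A_1)$, since a phase of degree at most one is a constant times a Walsh character.

**$(A_k)$ implies $(B_k)$.** Choose $1\le A\le\ell^{O(1)}$ such that $(A_k)$, with parameter $\rho/2$, gives $|S|\le A\lambda$ for all $\lambda\ge\lambda_0$. Put $j=\lceil4A\lambda\rceil$ and $\sigma=(\lambda/(8j))^2$, so that $1/\sigma\le\ell^{O(1)}$.

By the extremal property of Chebyshev polynomials, every real polynomial $p$ of degree at most $j$ satisfies
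$$|p(1)|\le\cosh\big(j\operatorname{arcosh}(1+8\sigma)\big)\max_{[1/2,1-\sigma]}|p|\le e^{4j\sqrt\sigma}\max_{[1/2,1-\sigma]}|p|.$$
By duality, there is a finitely supported signed measure $\nu$ on $[1/2,1-\sigma]$ with total variation $\|\nu\|\le2^\lambda$ and $\int\theta^i\,d\nu=1$ for $0\le i\le j$. Put
$$D'=D-\int\mathsf N_\theta D\,d\nu(\theta).$$
Then $D'/(1+\|\nu\|)\in\mathcal D_{\rho/2}$, and $\mathcal E_S(D')=0$ whenever $|S|\le j$. So $(A_k)$, with $4\lambda$ in place of $\lambda$, gives
$$|\mathbb E\,FD'|<2^{-4\lambda}(1+2^\lambda)\le2^{-\lambda-1}.$$
Hence $|\mathbb E\,F\,\mathsf N_\theta D|\ge2^{-2\lambda-1}$ for some $\theta\le1-\sigma$. As $\mathsf N_\theta$ is self-adjoint and $|D|\le1$,
$$\sum_S\theta^{2|S|}\mathcal E_S(F)=\|\mathsf N_\theta F\|_2^2\ge2^{-4\lambda-2}.$$
Since $\sum_S\mathcal E_S(F)=1$, the sets with $|S|>(4\lambda+3)/\sigma$ contribute at most $2^{-4\lambda-3}$. The other sets are small, and pigeonholing gives $(B_k)$.

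**$(B_{k-1})$ implies $(A_k)$.** Write $L'=L_{k-1}$.

*Claim.* Let $F$ be any phase of degree at most $k$ with $|\mathbb E\,FD|$ large, and let $t\ge L'$. Let $W$ be a subspace whose vectors are, within each cell, constant on the levels in $(t-L',t]$. Then $[F]_{V_t,W}$ is large.

By (1), $\mathbb E_{h\in W}\mathbb E\,\partial_hF\,\partial_hD$ is large. Fix $h$ and all digits outside these $L'$ levels. The remaining digits form a copy of $\Omega_{L'}$, on which $\partial_hF$ is a phase of degree at most $k-1$.

On each cell of this copy, bitwise addition of $h$ is either the identity or $y\mapsto2^{L'}-1-y$. Both maps are integer affine. So the restriction of $\partial_hD$ lies in $\mathcal D_{\rho^2}$.

Apply $(B_{k-1})$ to the large proportion of fixings that have large correlation, and pigeonhole the resulting set $S$. Since (3) is nonnegative for every fixing, the average
$$\mathbb E_{h\in W}\mathcal E_{V_t,S}(\partial_hF)=\mathbb E_{\xi\in V_t}w_S(\xi)[\partial_\xi F]_W$$
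is large. It is at most $[F]_{V_t,W}$, because $[\partial_\xi F]_W\ge0$. This proves the claim.

Now write $F=e(P)$ and take the levels as blocks. Call the $r+1$ levels $t\ge kL'$ *high*. We modify $P$ boundedly many times, keeping $|\mathbb E\,e(P)D|$ large.

First consider the sets $B$ that contain a high level and satisfy $2\le|B|\le k$. We make their components zero, in decreasing order of $|B|$. When we reach $B$, all components strictly containing it are already zero.

Start at $\max B$, and move to the next lower element of $B$ as long as the gap is less than $L'$. This ends at some $t\in B$ with $t\ge L'$ and $B\cap(t-L',t)=\emptyset$. Apply the claim with $W=V_{t'}$, for any $t'\in B\setminus\{t\}$. By (1), $[e(P)]_{(V_b)_{b\in B}}$ is large, so Lemma 5(a) lowers $\deg P_B$. After at most $k$ repetitions, $P_B=0$.

Next let $t$ be high. Only $P_{\{t\}}$ now depends on level $t$. Apply the claim with $W$ the space of vectors that are constant on each whole cell. This space projects onto $V_t$, so
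$$[e(P)]_{V_t,W}=[e(P_{\{t\}})]_{V_t,V_t}=\sum_w|\mathbb E\,e(P_{\{t\}})w|^4$$
is large. By Parseval, some Walsh coefficient of $e(P_{\{t\}})$ is large. Repeating this with Lemma 5(b), we make $\deg P_{\{t\}}\le1$ for every high $t$.

Now $e(P)$ is a Walsh character on the high levels times a function of the other levels. Let $S$ be the top part of this character. The correlation with $D$ is nonzero, so $\mathcal E_S(D)>0$. Fix the other levels so that the correlation remains large. Lemma 6 then shows that $S$ is small. ∎

From now on $L=L_d$.

**Corollary 8.** Take $O(\ell)$ disjoint intervals $J$ of positions in $[0,n)$, and identify the digit strings on their union with $G=\prod_J\mathbb Z/2^{|J|}\mathbb Z$. Let $V$ be the span of those positions in the union that lie in a given residue class modulo $L$.

Suppose that $F$ is a phase of degree at most $d$ in these digits, and that $[F]_{G,\dots,G}$, with $s$ copies of $G$, is large. Then $\mathcal E_{V,S}(F)$ is large for some small $S$.

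*Proof.* The hypothesis says that $\mathbb E\,FD$ is large, with $D$ as in (4). Take as cells the intervals of length $L$ that lie within some $J$ and end in the given residue class. After the digits outside the cells are fixed, $D$ is flat.

Apply $(B_d)$ to a large proportion of these fixings, pigeonhole, and average. We obtain a small $S_0$ with $\mathcal E_{V',S_0}(F)$ large, where $V'$ is spanned by the top positions of the cells. Each $J$ contains at most one position of $V$ that is not in $V'$. Use the last expression in (3), and pigeonhole over these $O(\ell)$ positions. ∎

## 4. Type I and Type II sums

### Colouring the digits

Split each interval $[(2^j-1)\lambda_0,(2^{j+1}-1)\lambda_0)$, $j\ge0$, into $K$ consecutive, possibly empty, intervals of length at most $2^j\lambda_0/K+1$. Colour them $1,\dots,K$. Use this pattern on the lower half of the positions $[0,n)$, and its reflection under $i\mapsto n-1-i$ on the upper half, truncating at the middle.

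Call the resulting nonempty intervals $J=[J^-,J^+)$ *windows*. There are $O(\ell)$ windows. Summing a geometric series gives, for every colour $c$ and every $u\ge0$,
$$\sum_{\substack{J\text{ of colour }c\\ J\text{ meets }[0,u)\cup[n-u,n)}}|J|\le\frac{4u}K+O(\lambda_0).\tag{5}$$

For $T\subseteq[K]$, let $n(T)$ be the number of positions with colour in $T$. Writing $\|\cdot\|$ for distance to the nearest integer, put
$$\mathcal B(T)=\{x\in\mathbb Z:\|x/2^{J^+}\|\le2^{-|J|}\text{ for all windows }J\text{ with colour in }T\}.$$
If two integers have the same digits in the colours $T$, their difference lies in $\mathcal B(T)$. We write $a\sim A$ for $A\le a<2A$.

**Lemma 9.** Let $|T|,|T'|\le2d$. Let $A,Y$ be positive integers with $AY=N$ and $Y\ge N^{1/4}$. Then
$$\mathbb E_{a\sim A}\#\{|h|<Y:ah\in\mathcal B(T)\}\le2^{O(\lambda_0)-n(T)}Y.$$
If also $A\ge N^{1/4}$, then
$$\mathbb E_{a,a'\sim A}\#\{|h|<Y:ah\in\mathcal B(T),\ a'h\in\mathcal B(T')\}\le2^{O(\lambda_0)-n(T)-n(T')}Y.$$

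*Proof.* Put $Q(\alpha)=\min_{q\ge1}\max(q,N\|q\alpha\|)$. Dirichlet's theorem gives $Q(\alpha)\le\sqrt N$. Applied with parameter $2N/Q(\alpha)$, it also gives a reduced fraction $p/q$ with
$$|\alpha-p/q|\le q^{-2},\qquad Q(\alpha)\le q\le2N/Q(\alpha).\tag{6}$$
The lower bound on $q$ holds because $N\|q\alpha\|\le Q(\alpha)/2$.

The standard estimates of Vinogradov (see [IK, Ch. 13]) state that
$$\sum_{a\sim A}\min(Y,\|a\alpha\|^{-1})\ll(N/q+A+q)\log(2Aq),$$
$$\sum_{a\sim A}\min(Y,\|a\alpha+\beta\|^{-1})\ll(A/q+1)(Y+q\log2q).$$
Therefore
$$\mathbb E_{a\sim A}\Big|\sum_{|h|<Y}e(h(a\alpha+\beta))\Big|\ll nY\,Q(\alpha)^{-1/2}\tag{7}$$
for $\beta=0$, and for all $\beta$ if $A\ge N^{1/4}$.

Majorize each condition defining $\mathcal B(T)$ by $5\cdot2^{-|J|}$ times the Fejér kernel of order $2^{|J|-1}$. This gives
$$1_{\mathcal B(T)}(x)\le2^{O(\ell)-n(T)}\sum_kc_k\,e(\alpha_kx),\qquad\alpha_k=\sum_Jk_J2^{-J^+},$$
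where $0\le c_k\le1$ and $|k_J|<2^{|J|-1}$. For the second assertion, apply (7) in $a$ and in $a'$, and take the geometric mean of the two bounds. Both assertions then follow from
$$\sum_kQ(\alpha_k)^{-1/4}\le2^{O(\lambda_0)}.$$
Since $n\le2^{\lambda_0}$, dyadic summation reduces this to proving, for integers $t\ge0$, that
$$\#\{k:Q(\alpha_k)\le2^t\}\le2^{t/4+O(\lambda_0)}.\tag{8}$$

Fix $k_J$ for the windows meeting $[0,2t)\cup[n-2t,n)$. By (5) and $K=64d$, there are at most $2^{t/4+O(\lambda_0)}$ choices. If $4t\ge n$, we are done.

Otherwise let $\gamma$ be the contribution of the remaining windows to $\alpha_k$. It is a multiple of $2^{2t-n}$, and $|\gamma|\le2^{-2t}$. It determines the remaining $k_J$: at the highest window where two choices differed, their difference would have to be divisible by $2^{|J|}$, which is impossible.

If $Q(\alpha_k)\le2^t$, then $\alpha_k$ is within $2^{t-n}$ of a rational with denominator at most $2^t$. Such rationals are $2^{-2t}$-separated, so only $O(1)$ of them can occur. Each allows $O(1)$ values of $\gamma$. This proves (8). ∎

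### Isolating one factor

Put $G_c=\prod_{J\text{ of colour }c}\mathbb Z/2^{|J|}\mathbb Z$. For an integer $x\ge0$, let $\langle x\rangle\in\prod_cG_c$ have coordinates $\lfloor x/2^{J^-}\rfloor\bmod2^{|J|}$. Functions of $n$ digits are regarded as functions of $\langle x\rangle$, and so as $N$-periodic functions of $x$.

The next proof combines the Cauchy–Schwarz argument of [BNS] with shifts that leave chosen digits unchanged, in the spirit of [MR1] and [Sp].

**Proposition 10.** Let $F=\prod_{T\subseteq[K],\,|T|\le d}F_T$, where $|F_T|=1$ and $F_T$ depends only on the digits with colours in $T$. Let $1\le|T_0|\le d$, and suppose that $F_T=1$ whenever $T\supsetneq T_0$.

If $|\sum_{x<X}f(x)F(x)|\ge2^{-\lambda}N$, then the box average of $F_{T_0}$ along the groups $G_c$, $c\in T_0$, each repeated $s$ times, is large.

*Proof.* Put $R=s|T_0|\ge2$. The box average is at least $1/N$: the terms whose first increment is zero contribute this much, and every other first increment contributes a nonnegative amount. So we may assume that $\lambda/n$ is less than a sufficiently small constant.

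**Step 1: Vaughan's identities.** With $U=N^{1/3}$,
$$\Lambda=\Lambda_{\le U}+\mu_{\le U}*\ln-\mu_{\le U}*\Lambda_{\le U}*1+\mu_{>U}*\Lambda_{>U}*1,$$
$$\mu=2\mu_{\le U}-\mu_{\le U}*\mu_{\le U}*1+\mu_{>U}*\mu_{>U}*1.$$
Also $1_{\rm odd}(x)=1-1_{2\mid x}$. The first term of each displayed identity is negligible.

Split the other terms dyadically, and remove the logarithm by partial summation. All coefficients are $O(n\tau(\cdot))$, where $\tau$ is the divisor function. Remove them by Cauchy–Schwarz, using $\sum_{x\le y}\tau(x)^2\ll y(\log2y)^3$. We obtain a power of two $A$, $Y=N/A$ and $\eta=2^{-O(\lambda)}$ such that
$$\mathbb E\max_{I\subseteq[1,Y]}\Big|\sum_{b\in I}\Phi(b)\Big|\ge2\eta Y.\tag{9}$$
Here $I$ ranges over intervals, and one of two cases holds.

- *Type I:* $A\le N^{2/3}$, the average is over $a\sim A$, and $\Phi(b)=F(ab)$.
- *Type II:* $N^{1/4}\le A\le N^{3/4}$, the average is over $a,a'\sim A$, and $\Phi(b)=F(ab)\overline{F(a'b)}$.

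We treat Type II. For Type I, delete all conditions and factors involving $a'$, together with the terms $n(T_j)$ below, and use the first part of Lemma 9.

**Step 2: choosing $a,a'$.** List all subsets of $[K]$ of size at most $d$ as $T_1,\dots,T_s$, allowing repetitions. Put $g=\lceil C_0\lambda\rceil$, with $C_0$ a sufficiently large constant, and $H=2^{-g}Y$. We may assume $g\le n/4$, so $H$ is a positive integer. Let
$$\mathcal X=\{1\le x\le4N:\|x/2^i\|\le R2^{-g}\text{ for some }g<i\le n\}.$$
Then $|\mathcal X|\ll n2^{-g}N$, so Cauchy–Schwarz gives $\sum_{x\in\mathcal X}\tau(x)\ll n^22^{-g/2}N$. Choose $C_0$ so that this sum is at most $\eta^2N/64$ and $2RH\le\eta Y/4$.

By (9), Lemma 9 and Markov's inequality, we can fix $a,a'$ with the following three properties.

1. $|\sum_{b\in I}\Phi(b)|\ge\eta Y$ for some interval $I\subseteq[1,Y]$.
2. At most $\eta Y/4$ integers $1\le b\le2Y$ have $ab\in\mathcal X$ or $a'b\in\mathcal X$.
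3. For each $1\le j\le s$, the number of $|h|<Y$ with $ah\in\mathcal B(T_0\cup T_j)$ and $a'h\in\mathcal B(T_j)$ is at most $2^{O(\lambda)-n(T_0\cup T_j)-n(T_j)}Y$.

**Step 3: choosing shifts.** For each of the $R$ pairs $v=(j,c)\in[s]\times T_0$, classify the integers $0\le h<H$ according to

- the digits of $ah$ with colours in $(T_0\cup T_j)\setminus\{c\}$;
- the digits of $a'h$ with colours in $T_j$;
- the digits of $ah$ and $a'h$ in positions $[\max(0,J^--g),J^-)$, for every window $J$.

Let $\mathcal H_v$ be a largest class. Then
$$|\mathcal H_v|\ge2^{-O(\lambda\ell)-n(T_0\cup T_j)-n(T_j)}\,|G_c|\,Y.$$
Choose $h_v\in\mathcal H_v$ independently and uniformly. Let $u_v\in G_c$ be the colour-$c$ part of $\langle ah_v\rangle$. Two elements of $\mathcal H_v$ with the same $u_v$ have a difference counted in property 3. Hence
$$\max_u\Pr(u_v=u)\le\Theta/|G_c|,\qquad\Theta=2^{O(\lambda\ell)}.\tag{10}$$

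Fix reference elements $h_v^*\in\mathcal H_v$, and put $h^*=\sum_vh_v^*$. Shifting $b$ by $\sum_vh_v$ changes the sum in property 1 by at most $2RH\le\eta Y/4$. By property 2, there is therefore some $b\in I$ with $a(b+h^*),a'(b+h^*)\notin\mathcal X$ and
$$\Big|\mathbb E_h\Phi\Big(b+\sum_vh_v\Big)\Big|\ge\eta/2.\tag{11}$$

**Step 4: the carries are constant.** In the addition $ab+\sum_vah_v$, the carry into position $i=J^-$ is the integer part of
$$\{ab/2^i\}+\sum_v\{ah_v/2^i\}.$$
If $i\le g$, this expression is constant on $\prod_v\mathcal H_v$. If $i>g$, it differs by less than $R2^{-g}$ from its value at the reference elements. That value is more than $R2^{-g}$ from every integer.

So the carry is constant in both cases, and the same holds for $a'$. Thus there are fixed $y,y'\in\prod_cG_c$ with
$$\Big\langle a\Big(b+\sum_vh_v\Big)\Big\rangle=y+\sum_v\langle ah_v\rangle,\qquad\Big\langle a'\Big(b+\sum_vh_v\Big)\Big\rangle=y'+\sum_v\langle a'h_v\rangle.$$

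**Step 5: removing the other factors.** In (11), the factor $\overline{F_{T_j}(a'\,\cdot)}$ does not depend on $h_{(j,c)}$, for any $c\in T_0$. If $T_j\not\supseteq T_0$, the factor $F_{T_j}(a\,\cdot)$ does not depend on $h_{(j,c)}$ for $c\in T_0\setminus T_j$. The only other nontrivial factor is $F_{T_0}(y''+\sum_vu_v)$, for a fixed $y''$.

We may sample $h_v$ by first choosing a uniformly random preimage of each possible value of $u_v$, and then sampling $u_v$. Fix the preimages so that (11) persists. Then
$$\Big|\mathbb E_uF_{T_0}\Big(y''+\sum_vu_v\Big)\prod_vg_v(u)\Big|\ge\eta/2,$$
where $g_v$ is $1$-bounded and does not depend on $u_v$.

By (10), we can replace the law of each $u_v$ by the uniform law on its group, at total cost $\Theta^{-R}$. To do so, absorb its density, divided by $\Theta$, into some $g_{v'}$ with $v'\ne v$. Inequality (2) now bounds the required box average below by $(\eta\Theta^{-R}/2)^{2^R}$, which is large. ∎

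## 5. Proof of Theorem 3

Take $\lambda=\lambda_0$ and $\phi=f1_{[0,X)}$. Partition the positions into $KL$ blocks, according to colour and residue modulo $L$. For a set $B$ of blocks, let $\operatorname{col}B$ be its set of colours.

We modify $P$ boundedly many times, keeping $|\mathbb E\,\phi\,e(P)|$ large. At each stage put
$$F_T=e\Big(\sum_{\operatorname{col}B=T}P_B\Big).$$

**Components with at least two blocks.** Order the sets with $2\le|B|\le d$ by decreasing $|\operatorname{col}B|$, breaking ties by decreasing $|B|$. Every set precedes its proper subsets. We make the components zero in this order.

Suppose that we have reached $B$, and put $T_0=\operatorname{col}B$. Then $P_{B'}=0$ for $B'\supsetneq B$, and $F_T=1$ for $T\supsetneq T_0$. So Proposition 10 applies. We claim that
$$[e(P)]_{(V_b)_{b\in B}}=[F_{T_0}]_{(V_b)_{b\in B}}\quad\text{is large}.\tag{12}$$
The equality holds because only $P_B$ survives the derivatives.

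If $|T_0|=1$, choose $b\in B$. By Corollary 8, $[F_{T_0}w_S]_{V_b}$ is large for some $S$ contained in block $b$. Add the other directions of $B$ using (1). They annihilate $w_S$, and (12) follows.

If $|T_0|\ge2$, choose a block $b(c)\in B$ of each colour $c\in T_0$. Start from the box average in Proposition 10. One colour at a time, we replace the $s$ copies of $G_c$ by one copy of $V_{b(c)}$, switching to bitwise addition in that colour.

To justify one replacement, let $\mathbf H$ be the current nonempty list of directions in the other colours. Differentiate $F_{T_0}$ along increments from $\mathbf H$, and fix all digits outside colour $c$. This gives a random phase $\Psi$ of degree at most $d$ in the digits of colour $c$, because $\Psi$ is a product of restrictions of $F_{T_0}$ and their conjugates.

The current box average is $\mathbb E[\Psi]_{G_c,\dots,G_c}$, and it is large. By Corollary 8 and pigeonholing, there is a single $S$ for which
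$$\mathbb E\,\mathcal E_{V_{b(c)},S}(\Psi)=\mathbb E_{\xi\in V_{b(c)}}w_S(\xi)[\partial_\xi F_{T_0}]_{\mathbf H}$$
is large. This is at most $[F_{T_0}]_{V_{b(c)},\mathbf H}$, so the replacement preserves largeness. After all colours have been replaced, (1) gives (12).

By (12), Lemma 5(a) lowers $\deg P_B$ while keeping the correlation large. Earlier components stay zero. After at most $d$ repetitions, $P_B=0$.

**Single blocks.** Now $P=P(0)+\sum_bP_{\{b\}}$. Let $b$ have colour $c$. Proposition 10 with $T_0=\{c\}$, followed by Corollary 8, gives a small set $S_b$ such that
$$\mathcal E_{V_b,S_b}(F_{\{c\}})=|\mathbb E\,e(P_{\{b\}})w_{S_b}|^2$$
is large. If $\deg P_{\{b\}}\ge2$, apply Lemma 5(b) and repeat. Once $\deg P_{\{b\}}\le1$, the same conclusion forces $e(P_{\{b\}})=w_{S_b}$ with $S_b$ small.

At the end, $e(P)$ is a constant times $w_S$, where $S=\bigcup_bS_b$ is small. Its correlation with $\phi$ is large. ∎

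## 6. Degree one, and the remaining proofs

The next lemma follows the method of Harman and Kátai [HK] and Green [G].

**Lemma 11.** There is an absolute $c>0$ such that, whenever $|S|\le c\sqrt n/\log n$,
$$\Big|\sum_{x<X}f(x)w_S(x)\Big|\ll N2^{-c\sqrt n}.$$

*Proof.* We use two classical facts. First, the minor arc estimates for $\Lambda$ and $\mu$ [IK, Ch. 13], together with (6), give
$$\sum_{x<X}f(x)e(\alpha x)\ll n^4N\big(Q(\alpha)^{-1/4}+N^{-1/10}\big).\tag{13}$$
The contribution of $1_{\rm odd}$ is a geometric series and obeys the same bound.

Second, there is $c_0>0$ such that
$$\sum_{x\le y,\ x\equiv b\ (q)}f(x)\ll N2^{-c_0\sqrt n}\tag{14}$$
for all $y\le N$, all $b$, and all powers of two $q\le2^{c_0\sqrt n}$. This is the prime number theorem in progressions and its Möbius analogue [MV, §11.3], [G]. Exceptional zeros do not arise, because a real primitive character of $2$-power conductor has conductor at most $8$. For $\mu$, even residue classes reduce to odd ones.

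Put $m=\lceil c_0\sqrt n/4\rceil$. Let $\psi$ be the $1$-periodic function equal to $1$ on $(0,\frac12)$ and $-1$ on $(\frac12,1)$. Then $(-1)^{x_i}=\psi((x+\frac12)/2^{i+1})$.

The Fejér mean of $\psi$ of order $2^m$ is $1$-bounded, and for large $n$ its coefficients have $\ell^1$-norm at most $n$. Its error at $y$ is $O(2^{-m}/\|2y\|)$. At the points $(x+\frac12)/2^{i+1}$, $x<N$, this error has mean $O(n2^{-m})$. Replacing each factor of $w_S$ gives
$$\Big|\sum_{x<X}f(x)w_S(x)\Big|\ll n^32^{-m}N+n^{|S|}\max_\alpha\Big|\sum_{x<X}f(x)e(\alpha x)\Big|,$$
where $\alpha=\sum_{i\in S}k_i2^{-i-1}$ with $|k_i|<2^m$. It suffices to bound the maximum by $O(N2^{-c_1\sqrt n})$, with $c_1>0$ independent of $c$.

If $Q(\alpha)>2^m$, use (13). Otherwise $|\alpha-p/q|\le2^m/N$ for a reduced fraction with $q\le2^m$. Since $4m(|S|+1)\le n/2$ for large $n$, some interval $[j,j+4m)$ with $0\le j\le n/2$ misses $S$. Then $\|2^j\alpha\|\le n2^{-3m}$, so
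$$\|2^jp/q\|\le n2^{-3m}+2^{m-n/2}<1/q.$$
Thus $q$ divides $2^j$. Partial summation and (14) bound the sum by $O(2^{2m}N2^{-c_0\sqrt n})$, which suffices. ∎

**Proof of Theorem 1.** Take $\lambda_0=\lfloor\sqrt n/(\log n)^{C+2}\rfloor$, with $C$ from Theorem 3. If the sum were at least $2^{-\lambda_0}N$, then Theorem 3 would contradict Lemma 11 for large $n$. ∎

**Proof of Theorem 2.** Under the stated hypothesis, Baker and Harman [BH] proved that there is $\delta>0$ with
$$\sup_\alpha\Big|\sum_{x<X}\mu(x)e(\alpha x)\Big|\ll N^{1-\delta}.$$

The Fourier coefficient of $w_S$ at $\alpha\in N^{-1}\mathbb Z/\mathbb Z$ has modulus
$$\prod_{i\in S}|\sin(\pi2^i\alpha)|\prod_{i\notin S}|\cos(\pi2^i\alpha)|.$$
Split the positions into the elements of $S$ and the $|S|+1$ possibly empty runs outside $S$. A run $[i,i+t)$ contributes a normalized Dirichlet kernel in $2^i\alpha$. Its sum over the $2^t$ values of $2^i\alpha$ with $2^{i+t}\alpha$ given is $O(t+1)$. The corresponding sum for an element of $S$ is at most $2$.

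Sum from the lowest positions upward and apply the AM–GM inequality. This bounds the Fourier $\ell^1$-norm of $w_S$ by $(C_1n/(|S|+1))^{|S|+1}$, with $C_1$ absolute. Hence there is $\delta'>0$ such that
$$\Big|\sum_{x<X}\mu(x)w_S(x)\Big|\ll N^{1-\delta/2}\qquad\text{whenever }|S|\le\delta'n.$$

Apply Theorem 3 with $\lambda_0=\lceil\varepsilon n\rceil$, where $0<\varepsilon<1/5$ satisfies $\varepsilon(\log(1/\varepsilon))^C<\min(\delta',\delta/2)$. For large $n$, a sum of size at least $2^{-\lambda_0}N$ would contradict the last bound. ∎

**Proof of Corollary 4.** For (a), let the equations be $Q_1=\dots=Q_m=0$. Then $1_Z=\mathbb E_{t\in\mathbb F_2^m}(-1)^{\sum t_iQ_i}$, so the bound of Theorem 1 applies to $\sum_{x\in Z}(\Lambda-2\cdot1_{\rm odd})(x)$.

The indicator of the odd elements of $Z$ is the nonzero polynomial $x_0\prod_i(1+Q_i)$, of degree at most $dm+1$. By the minimum distance of Reed–Muller codes, $Z$ has at least $N2^{-dm-1}$ odd elements. This dominates the error term.

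For (b), Tao and Ziegler [TZ] proved that a $1$-bounded function on $\mathbb F_2^n$ with $U^k$-norm at least $\delta$ has correlation at least $c(k,\delta)>0$ with a possibly non-classical phase of degree at most $k-1$. Theorem 1 excludes this for $\mu$ when $n$ is large. ∎
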